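\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Estimation with Limited Communication between Two Terminals: A Single-Letter Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a single-letter formula for the local minimax error with which two terminals can estimate a parameter of their joint distribution, for any positive communication rate and any number of messages. The one-message case is the side-information form of the multiterminal estimation problem studied since the 1980s. The converse shows that the part of the score which is not a sum of local functions tensorizes, so that rate splitting is optimal for product sources. We evaluate the formula for Gaussian correlations, where interaction does not help at any rate. We also show that $k$ bits estimate a Gaussian or binary correlation $\rho$ with optimal local error $(1-\rho^2)^2/(2k\ln2)$, closing the gap left by Hadar, Liu, Polyanskiy and Shayevitz.
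\end{abstract}

\section{Introduction}
The estimation of a parameter of a joint distribution from separately compressed observations was studied by Zhang and Berger \cite{zb}, who gave a single-letter achievable variance. Han and Amari \cite{ha95} improved it by binning and by using the types known to the encoders. For one-way communication to a terminal with side information, Ahlswede and Burnashev \cite{ab} obtained a multi-letter characterization. To our knowledge, however, no matching single-letter converse has been found, even for one message; see \cite{ha98,amari}.

More is known for the correlation $\rho$ of a Gaussian or binary pair when samples are unlimited and $k$ bits are exchanged. Hadar and Shayevitz \cite{hs} and Hadar, Liu, Polyanskiy and Shayevitz \cite{hlps} placed the local minimax squared error asymptotically between
\begin{align}\label{gap}
\frac{(1-|\rho|)^2}{2k\ln 2}\quad\text{and}\quad\frac{(1-\rho^2)^2}{2k\ln 2}.
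\end{align}
These bounds agree only at $\rho=0$, and their ratio tends to $4$ as $|\rho|\to1$.

In this paper we solve both problems. Suppose terminals A and B observe $n$ independent copies of $X$ and $Y$ respectively, and exchange $r$ messages of total rate $R$. Let $s(X,Y)$ be the score of the parameter. We show that the local minimax squared error is asymptotically $1/(nJ_r(R))$, where
\begin{align}\label{main}
J_r(R)=\E s^2-\inf_{\Pi,\varphi,\chi}\E\big(s-\varphi(\Pi,X)-\chi(\Pi,Y)\big)^2 .
\end{align}
Here $\Pi$ ranges over $r$-message protocols on \emph{one} copy of $(X,Y)$ with $I(\Pi;X|Y)+I(\Pi;Y|X)\le R$. For $r=1$ the optimal scheme is of the Han--Amari type, and our contribution is the converse.

For the correlation of a standard Gaussian pair, with $R$ in nats, (\ref{main}) becomes
\begin{align}\label{gauss}
J_r(R)=\frac{1+\rho^2}{(1-\rho^2)^2}\cdot\frac{e^{2R}-1}{e^{2R}+\rho^2}
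\end{align}
for every $r$. Its slope at $R=0$, together with a similar computation for binary sources, shows that the upper bound in (\ref{gap}) is the true value.

The proof takes its main idea from secret key generation. Liu, Cuff and Verd\'u \cite{lcv} showed that rate splitting is optimal for product sources, using auxiliary variables that contain the past of one sequence and the future of another. Such auxiliaries are also familiar from interactive source coding \cite{kaspi,br} and key generation \cite{lcv17}, where they decompose mutual informations. We find that they also decompose the least-squares residual in (\ref{main}), which Fisher information itself does not allow.

\section{Preliminaries}
Logarithms are natural. A source is a family $P_t$ of distributions of $(X,Y)$, indexed by $t$ in an open interval, of one of two kinds:
\begin{itemize}
\item[(F)] the alphabets are finite, and $P_t(x,y)$ is positive and continuously differentiable in $t$;
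\item[(G)] $P_t$ is a finite product of standard Gaussian pairs whose correlations lie in $(-1,1)$ and are continuously differentiable in $t$.
\end{itemize}
Fix a parameter value $\theta$ and let $s=\partial_t\log P_t|_{t=\theta}$. Expectations are under $P_\theta$ unless indicated otherwise.

An \emph{$r$-message protocol} is $\Pi=(W,M_1,\dots,M_r)$. The public randomness $W$ is independent of $(X,Y)$. Each $M_j$ lies in a finite set $\mathcal M_j$. It is a randomized function of $(X,W,M^{j-1})$ for odd $j$, and of $(Y,W,M^{j-1})$ for even $j$. Consequently the distribution of $(X,Y)$ given $\Pi=\pi$ has the form
\begin{align}\label{rect}
Q_\pi(x,y)\propto f_\pi(x)g_\pi(y)P_\theta(x,y),\qquad 0\le f_\pi,g_\pi\le1.
\end{align}
The \emph{cost} of $\Pi$ is
\begin{align}\label{cost}
C(\Pi)=I(\Pi;X|Y)+I(\Pi;Y|X)=\sum_{j=1}^r I_j,
\end{align}
where $I_j=I(M_j;X|Y,W,M^{j-1})$ for odd $j$, with $X$ and $Y$ exchanged for even $j$. In particular $C(\Pi)\le H(M^r|W)$.

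For a square-integrable $S$, define the \emph{residual}
\begin{align}
L(S;X,Y|\Pi)=\inf_{\varphi,\chi}\E\big(S-\varphi(\Pi,X)-\chi(\Pi,Y)\big)^2,
\end{align}
where $\varphi,\chi$ are square-integrable (equivalently, bounded). We write $v_Q(S)$ for the residual when $\Pi$ is constant and $(X,Y)\sim Q$. Then
\begin{align}\label{pointwise}
L(S;X,Y|\Pi)\ge\E\, v_{Q_\Pi}(S),
\end{align}
with equality if $\Pi$ takes finitely many values. Projections on sums of local functions are standard in semiparametric statistics \cite{brw}. Put
\begin{align}
J(\Pi)&=\E s^2-L(s;X,Y|\Pi),\\
J_r(R)&=\sup\{J(\Pi):C(\Pi)\le R\},
\end{align}
where the supremum is over $r$-message protocols, and let $J_\infty=\sup_rJ_r$.

An \emph{$(n,k)$ code} is a protocol for $n$ independent copies $(X^n,Y^n)$ with $\sum_j\log|\mathcal M_j|\le k$, together with an estimate $\hat\theta$ computed by the recipient of the last message. The local minimax error is
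\begin{align}
\mathcal E_r(n,k,\delta)=\inf\sup_{|t-\theta|\le\delta}\E_t(\hat\theta-t)^2,
\end{align}
where the infimum is over $(n,k)$ codes with $r$ messages. For $r=\infty$ the number of messages is unrestricted. The converse below uses only $H(M^r|W)\le k$, so it also covers variable-length messages.

\section{Main Results}
\subsection{Tensorization}
\begin{theorem}\label{thm1} For $1\le r\le\infty$:\\
1) $J_r$ is nondecreasing, concave, and at most $\E s^2$.\\
2) For a product source $P_t=\prod_{i=1}^nP_{i,t}$ whose factors have the functions $J_{r,i}$,
\begin{align}\label{split}
J_r(R)=\sup_{\sum_iR_i\le R}\ \sum_{i=1}^nJ_{r,i}(R_i).
\end{align}
3) Every $r$-message protocol for $n$ independent copies of a source satisfies $J(\Pi)\le nJ_r(C(\Pi)/n)$.\\
4) For sources of kind (F), $J_1$ is unchanged if $W$ is constant and $|\mathcal M_1|\le|\mathcal X|+2$.
\end{theorem}
\begin{proof}
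1) Choosing between two protocols by a public coin averages both $C$ and $J$. The other claims are immediate.

2) The score is $\sum_is_i$, a sum of independent terms with zero mean. Run a protocol independently on each factor. The costs add, and the residual is at most the sum of the residuals. This proves ``$\ge$''.

Conversely, let $\Pi$ be a protocol for the product, and set
\begin{align}
\Pi_i=(\Pi,X^{i-1},Y_{i+1}^n).
\end{align}
We regard $(W,X^{i-1},Y_{i+1}^n)$, which is independent of $(X_i,Y_i)$, as public randomness. For odd $j$, the message $M_j$ is generated from $(X^n,W,M^{j-1})$. By (\ref{rect}), Lemma~\ref{lem1} in the appendix applies to $(W,M^{j-1})$. It shows that $X_{i+1}^n$, and hence $M_j$, is independent of $Y_i$ given $(W,M^{j-1},X^i,Y_{i+1}^n)$. Even $j$ is symmetric. Thus $\Pi_i$ is an $r$-message protocol for the $i$th factor.

By the independence of the factors and (\ref{markov}),
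\begin{align}
I(\Pi;X^n|Y^n)&=\sum_iI(\Pi_i,Y^{i-1};X_i|Y_i)\nonumber\\
&=\sum_iI(\Pi_i;X_i|Y_i).
\end{align}
Expanding in the reverse order gives $I(\Pi;Y^n|X^n)=\sum_iI(\Pi_i;Y_i|X_i)$. Hence $C(\Pi)=\sum_iC(\Pi_i)$. Finally, (\ref{super}) gives $J(\Pi)\le\sum_iJ(\Pi_i)$.

3) This follows from 1) and 2).

4) For one message, $Q_\Pi=P_{X|\Pi}P_{Y|X}$. Both $C(\Pi)$ and $\E\,v_{Q_\Pi}(s)$ are averages of functions of $P_{X|\Pi}$. By Carath\'eodory's theorem, $|\mathcal X|+2$ posteriors suffice to preserve these two averages and $P_X$. Now use (\ref{pointwise}).
\end{proof}

\subsection{The Local Minimax Error}
\begin{theorem}\label{thm2}
For sources of kind (F) or (G), $R>0$ and $1\le r\le\infty$,
\begin{align}
\lim_{\delta\downarrow0}\liminf_{n\to\infty}n\,\mathcal E_r(n,nR,\delta)=\frac1{J_r(R)},
\end{align}
and the same holds with $\limsup$ in place of $\liminf$.
\end{theorem}
\begin{proof}
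\emph{Converse.} Take an $(n,k)$ code in which, say, B estimates. Let $S$ be the score of $(X^n,Y^n)$ at $t$. The Fisher information of B's observation is
\begin{align}
\E_t\big(\E_t[S|\Pi,Y^n]\big)^2=\E_tS^2-\E_t\big(S-\E_t[S|\Pi,Y^n]\big)^2 .
\end{align}
Since $\E_t[S|\Pi,Y^n]$ is an admissible choice of $\chi$, this is at most $J(\Pi)$ evaluated at $t$. By Theorem~\ref{thm1} it is therefore at most $nJ_r^t(k/n)$, where the superscript marks the parameter value.

The van Trees inequality \cite{gl} bounds the Bayes risk below by the reciprocal of the average Fisher information plus the Fisher information of the prior. The squared-cosine prior on $[\theta-\delta,\theta+\delta]$ has information $\pi^2/\delta^2$, so
\begin{align}\label{vt}
\mathcal E_r(n,k,\delta)\ge\Big(\sup_{|t-\theta|\le\delta}nJ^t_r(k/n)+\frac{\pi^2}{\delta^2}\Big)^{-1}.
\end{align}

It remains to show that $\limsup_{t\to\theta}J_r^t(R)\le J_r(R)$. For kind (G) this follows from (\ref{split}) and the formula in Theorem~\ref{thm3}, whose proof does not use the present theorem. For kind (F), fix $\epsilon\in(0,1)$. If $t$ is near $\theta$, then $P_t\ge(1-\epsilon)P_\theta$ and the two scores differ by at most $\epsilon$. So for every protocol the residuals satisfy
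\begin{align}
\sqrt{L_t}\ge\sqrt{1-\epsilon}\,\big(\sqrt{L_\theta}-\epsilon\big).
\end{align}
Moreover, $I(\Pi;X|Y)$ is the minimum over $q$ of the average, under the source distribution, of the nonnegative function $D(P_{\Pi|x,y}\|q_{\Pi|y})$. The same holds for $I(\Pi;Y|X)$, so $C_t(\Pi)\ge(1-\epsilon)C_\theta(\Pi)$. The claim follows because the concave function $J_r$ is continuous on $(0,\infty)$.

\emph{Achievability.} By continuity it suffices to achieve $1/J(\Pi)$ for a protocol $\Pi$ with finitely many messages, $C(\Pi)<R$ and $J(\Pi)>0$. We simulate $n$ independent runs of $\Pi$ by the sampling and hashing method of \cite{br}, and then add a short local statistic, in the spirit of \cite{ha95}. Fix $\epsilon>0$ with $C(\Pi)+3r\epsilon<R$, where $r$ is the number of messages of $\Pi$.

Consider an odd round $j$; even rounds are symmetric. Let $Z=(W,M^{j-1})$, let $p(m|x,z)$ be the rule that generates $M_j$, and put
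\begin{align}
q(m|y,z)&=(1-\eta)P_\theta(m|y,z)+\eta/|\mathcal M_j|,\\
\imath&=\max\Big\{\log\frac{p(M_j|X,Z)}{q(M_j|Y,Z)},-\frac1\eta\Big\}.
\end{align}
The variable $\imath$ is bounded. Choosing first $\eta$ and then $\delta$ small, we have $\E_t\imath\le I_j+\epsilon$ for $|t-\theta|\le\delta$.

The terminals share independent uniform points $(a_l,T_l)$ of $\mathcal M_j^n\times[0,1]$. Terminal A selects the least $l$ with $T_l\le p^n(a_l|X^n,Z^n)$. The selected sequence has exactly the desired distribution, and $l\le n|\mathcal M_j|^n$ except with probability at most $e^{-n}$. Terminal B lists all $l\le n|\mathcal M_j|^n$ with
\begin{align}
T_l\le e^{n(I_j+2\epsilon)}q^n(a_l|Y^n,Z^n).
\end{align}
The expected size of this list is at most $ne^{n(I_j+2\epsilon)}$. By Hoeffding's inequality, it contains the selected index except with exponentially small probability. Terminal A sends a shared random hash of that index into $\lceil e^{n(I_j+3\epsilon)}\rceil$ bins. A collision in the list has probability at most $ne^{-n\epsilon}$.

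Outside an event of exponentially small probability, uniformly in $|t-\theta|\le\delta$, both terminals thus hold the transcripts of $n$ independent runs of $\Pi$.

Let $G^*$ be the projection of $s$ on the closure of the sums $\varphi(\Pi,X)+\chi(\Pi,Y)$. Then $\E G^*=0$ and $\E[G^*s]=\E (G^*)^2=J(\Pi)$. So we can choose bounded $\varphi,\chi$ whose sum $G$ has $\E[Gs]>0$ and $(\E[Gs])^2/\mathrm{Var}\,G$ arbitrarily close to $J(\Pi)$.

The sender of the last message appends the sum of its own function over the $n$ runs, rounded to an integer. This takes $O(\log n)$ nats, so the total is at most $nR$ for large $n$. The recipient then knows the empirical mean of $G$ to within $1/n$.

The function $m(t)=\E_tG$ is continuously differentiable with $m'(\theta)=\E[Gs]>0$. For small $\delta$, the recipient clips the empirical mean to $m([\theta-\delta,\theta+\delta])$ and applies $m^{-1}$. It follows that
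\begin{align}
\limsup_{n\to\infty}n\,\mathcal E_r(n,nR,\delta)\le\frac{\sup_t\mathrm{Var}_t\,G}{\inf_tm'(t)^2},
\end{align}
where $t$ ranges over $[\theta-\delta,\theta+\delta]$. Let $\delta\downarrow0$.
\end{proof}

\subsection{Gaussian and Binary Correlations}
\begin{theorem}\label{thm3}
For a standard Gaussian pair whose parameter is the correlation $\rho\in(-1,1)$, formula (\ref{gauss}) holds for all $R\ge0$ and $1\le r\le\infty$.
\end{theorem}
\begin{proof}
The density is proportional to $\exp(-K_0(x^2+y^2)/2+\kappa xy)$, where $K_0=1/(1-\rho^2)$ and $\kappa=\rho K_0$. Up to a sum of local functions the score is $cXY$, with
\begin{align}
c=\frac{d\kappa}{d\rho}=\frac{1+\rho^2}{(1-\rho^2)^2}=\kappa^2+K_0^2,
\end{align}
and $\E s^2=c$.

Let $C(\Pi)\le R$ and put $K=K_0e^R$. Then
\begin{align}
h(X|Y,\Pi)+h(Y|X,\Pi)&=\log\frac{2\pi e}{K_0}-C(\Pi)\nonumber\\
&\ge\log\frac{2\pi e}K.
\end{align}
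Apply part 2) of Lemma~\ref{lem2} to each posterior (\ref{rect}) and average. By (\ref{pointwise}),
\begin{align}\label{gbound}
J(\Pi)\le c-\frac{c^2}{\kappa^2+K_0^2e^{2R}},
\end{align}
and the right side equals that of (\ref{gauss}).

For the reverse inequality let $R>0$ and $V=X+N$, where $N$ is independent Gaussian noise of variance $1/(K_0(e^{2R}-1))$. Then $I(V;X|Y)=R$. The posterior given $V$ is Gaussian with diagonal precisions $K_0e^{2R}$ and $K_0$. By part 1) of Lemma~\ref{lem2}, $V$ attains (\ref{gbound}), with $\varphi,\chi$ polynomials. Now replace $V$ by increasingly fine finite quantizations. The cost stays at most $R$, and $\varphi,\chi$ are approximated in $L^2$ by martingale convergence.
\end{proof}

For several components the rate is allocated by water-filling.

\begin{corollary}
Consider a source of kind (G) with correlations $\rho_i$ and derivatives $\rho_i'$ at $\theta$. Let $\beta_i=2(\rho_i')^2/(1-\rho_i^2)^2$. For every $r$, the tradeoff is parameterized by $\mu>0$ as $R=\sum_iR_i$ and
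\begin{align}
J_r(R)=\sum_i\frac{\beta_i(1+\rho_i^2)}2\cdot\frac{e^{2R_i}-1}{e^{2R_i}+\rho_i^2}.
\end{align}
Here $R_i=0$ if $\beta_i\le\mu$, and otherwise $R_i>0$ solves
\begin{align}
e^{R_i}+\rho_i^2e^{-R_i}=(1+\rho_i^2)\sqrt{\beta_i/\mu}.
\end{align}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm3}, the $i$th term of (\ref{split}) has the decreasing derivative $\beta_i(1+\rho_i^2)^2/(e^{R_i}+\rho_i^2e^{-R_i})^2$. Apply the KKT conditions.
\end{proof}

\begin{theorem}\label{thm4}
Let $P_\rho(x,y)=(1+\rho xy)/4$ on $\{\pm1\}^2$, with parameter $\rho\in(-1,1)$.\\
1) Let $h_b$ be the binary entropy function. For $a\in[0,1]$,
\begin{align}
J_1\Big(h_b\big(\tfrac{1-\rho a}2\big)-h_b\big(\tfrac{1-a}2\big)\Big)=\frac{a^2}{1-\rho^2}.
\end{align}
2) $J_\infty(R)\le2R/(1-\rho^2)^2$ for all $R$, and $J_1(R)/R\to2/(1-\rho^2)^2$ as $R\downarrow0$.
\end{theorem}
\begin{proof}
By (\ref{rect}), every posterior has the form
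\begin{align}
Q(x,y)=\frac{(1+ax)(1+by)}{1+w}P_\rho(x,y),\quad w=\rho ab,
\end{align}
with $a,b\in[-1,1]$. If $Q>0$, the functions orthogonal to all sums of local functions are the multiples of $xy/Q(x,y)$. Therefore
\begin{align}\label{vbin}
v_Q(XY)=\frac{16}{\sum_{x,y}1/Q(x,y)}=\frac{(1-\rho^2)(1-a^2)(1-b^2)}{1-w^2}.
\end{align}
The last expression also holds when $Q$ has a zero, since the residual is then $0$. As $s=(XY-\rho)/(1-\rho^2)$, inequality (\ref{pointwise}) gives
\begin{align}\label{jbin}
J(\Pi)\le\frac{\E[1-\rho^2-v_{Q_\Pi}(XY)]}{(1-\rho^2)^2}.
\end{align}

The cost is the average over $\Pi$ of
\begin{align}
D(Q)=\E_Q\log\frac{(1+aX)(1+bY)}{(1+\rho aY)(1+\rho bX)}.
\end{align}
Put $m_l=a^{2l}+b^{2l}$. Expanding $(1+z)\log(1+z)$ in powers of $z$ gives
\begin{align}\label{dbin}
(1+w)D(Q)=\sum_{l\ge1}\frac{1-\rho^{2l}}{2l}\,m_l\Big(\frac1{2l-1}-\frac w{2l+1}\Big).
\end{align}

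1) For one message, $b=0$. Then (\ref{jbin}) reads $J(\Pi)\le\E[a^2]/(1-\rho^2)$, and $D(Q)=h_b(\frac{1-\rho a}2)-h_b(\frac{1-a}2)$. By (\ref{dbin}), $D(Q)$ is convex and increasing in $a^2$. Jensen's inequality gives the upper bound, and a binary symmetric test channel attains it.

2) The limit follows from 1) and the first term of (\ref{dbin}). For the bound it suffices to prove
\begin{align}\label{key}
1-\rho^2-v_Q(XY)\le2D(Q).
\end{align}
Multiply both sides by $(1+w)/(1-\rho^2)$, and put $p=|ab|$. The left side becomes
\begin{align}
\Lambda=\frac{m_1-p^2-w^2}{1-w}.
\end{align}
By the AM--GM inequality, $(1-\rho^{2l})/(1-\rho^2)\ge l|\rho|^{l-1}$. So the right side becomes at least
\begin{align}
\Gamma=\sum_{l\ge1}|\rho|^{l-1}m_l\Big(\frac1{2l-1}-\frac w{2l+1}\Big).
\end{align}
If $w\le0$, then $\Lambda\le m_1\le\Gamma$. If $w>0$, we may take $a,b,\rho>0$, and regrouping gives
\begin{align}
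\Gamma=m_1+\sum_{l\ge1}\rho^l\,\frac{m_{l+1}-pm_l}{2l+1}.
\end{align}
Again by AM--GM,
\begin{align}
m_{l+1}-pm_l&=(a-b)^2\sum_{j=0}^{2l}a^jb^{2l-j}\nonumber\\
&\ge(2l+1)(a-b)^2p^l .
\end{align}
Hence $\Gamma\ge m_1+(a-b)^2w/(1-w)$. This is at least $\Lambda$ because $p^2+w^2\ge2pw$.
\end{proof}

\begin{corollary}\label{cor2}
For Gaussian or binary correlation $\rho$, every $n$ and $k$, and $0<\delta<1-|\rho|$,
\begin{align}\label{finite}
\mathcal E_\infty(n,k,\delta)\ge\Big(\frac{2k}{(1-(|\rho|+\delta)^2)^2}+\frac{\pi^2}{\delta^2}\Big)^{-1}.
\end{align}
For every $1\le r\le\infty$,
\begin{align}
\lim_{\delta\downarrow0}\liminf_{k\to\infty}\,k\inf_n\mathcal E_r(n,k,\delta)=\frac{(1-\rho^2)^2}2,
\end{align}
and the same holds with $\limsup$. With $k$ counted in bits, this is the upper bound in (\ref{gap}).
\end{corollary}
\begin{proof}
The function (\ref{gauss}) is concave with slope $2/(1-\rho^2)^2$ at $0$. With Theorem~\ref{thm4}, this gives $nJ^t_\infty(k/n)\le2k/(1-t^2)^2$ for both sources, and (\ref{finite}) follows from (\ref{vt}). For the upper bound, apply Theorem~\ref{thm2} with $r=1$ and $n=\lfloor k/R\rfloor$, and let $R\downarrow0$.
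\end{proof}

\section{Discussion}
The Fisher information of the recipient's observation is not the right single-letter quantity. For the Gaussian test channel of Theorem~\ref{thm3}, the Fisher information of $(V,Y)$ grows with $R$ at initial slope only $2/(1-\rho^2)$. A block code does better because the sender can append a local statistic at no cost in rate. Once such statistics are included, the resulting quantity tensorizes.

Interaction is useless for Gaussian correlations, and for binary ones as $R\downarrow0$, but it is known to help for other sources \cite{liu}. We have not determined whether it helps for binary correlations at a fixed positive rate. Our results also do not settle the version in which both terminals send rate-limited messages to a third party, where linear codes \cite{km} can be useful. There Theorem~\ref{thm2} gives only a lower bound on the error, obtained by revealing one of the two sources to the estimator.

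\appendix
\begin{lemma}\label{lem1}
Suppose that, given $\Pi=\pi$, the pair $(X^n,Y^n)$ has a density of the form $f_\pi(x^n)g_\pi(y^n)\prod_ip_i(x_i,y_i)$. Let $\Pi_i=(\Pi,X^{i-1},Y_{i+1}^n)$. Then we have the Markov chains
\begin{align}\label{markov}
X_{i+1}^n-(\Pi_i,X_i)-Y^i,\qquad Y^{i-1}-(\Pi_i,Y_i)-X_i^n .
\end{align}
Moreover, for square-integrable $S_i=s_i(X_i,Y_i)$,
\begin{align}\label{super}
L\Big(\sum_iS_i;X^n,Y^n\Big|\Pi\Big)\ge\sum_iL(S_i;X_i,Y_i|\Pi_i).
\end{align}
\end{lemma}
\begin{proof}
Given $(\Pi,X^i,Y_{i+1}^n)$, the density is a function of $x_{i+1}^n$ times a function of $y^i$. This is the first chain, and the second is symmetric.

Let $\Delta_i$ be $S_i$ minus its projection on the closure of the sums $\varphi(\Pi_i,X_i)+\chi(\Pi_i,Y_i)$. It is a function of $(\Pi_i,X_i,Y_i)$, and
\begin{align}
\E[\Delta_i|\Pi_i,X_i]&=\E[\Delta_i|\Pi_i,Y_i]=0,\\
\E[\Delta_iS_i]&=\E\Delta_i^2=L(S_i;X_i,Y_i|\Pi_i).
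\end{align}
By (\ref{markov}), the first line strengthens to
\begin{align}
\E[\Delta_i|\Pi,X^n,Y_{i+1}^n]&=0,\label{o1}\\
\E[\Delta_i|\Pi,X^{i-1},Y^n]&=0.\label{o2}
\end{align}
By (\ref{o1}), $\Delta_i$ is orthogonal to every $\varphi(\Pi,X^n)$, and to $S_j$ and $\Delta_j$ for $j>i$. By (\ref{o2}), it is orthogonal to every $\chi(\Pi,Y^n)$, and to $S_j$ for $j<i$.

Thus the $\Delta_i$ are mutually orthogonal, and any $T=\sum_jS_j-\varphi(\Pi,X^n)-\chi(\Pi,Y^n)$ satisfies $\E[T\Delta_i]=\E\Delta_i^2$. Bessel's inequality gives $\E T^2\ge\sum_i\E\Delta_i^2$.
\end{proof}

In the next lemma $v(Q)=v_Q(XY)$. Call a density on $\mathbb R^2$ \emph{regular} if it is a Gaussian density times $e^{u_1(x)+u_2(y)}$, where $u_1,u_2$ and their first three derivatives are bounded. The proof of part 2) uses rotation invariance as in \cite{gn}, but rotates against many Gaussian copies at once, so that no extremizer is needed.

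\begin{lemma}\label{lem2}~\\
1) If $Q=e^\ell$ is regular and $\ell_{xy}=\kappa$, then
\begin{align}\label{cr}
v(Q)\ge\frac1{\kappa^2+\E[\ell_{xx}\ell_{yy}]},
\end{align}
with equality if $Q$ is Gaussian.\\
2) Let $|\kappa|<K_0\le K$, and let $P$ be the density proportional to $\exp(-K_0(x^2+y^2)/2+\kappa xy)$. If $Q\propto f(x)g(y)P(x,y)$ with $0\le f,g\le1$, then
\begin{align}\label{ext}
v(Q)\ge\frac1{\kappa^2+K^2}+\lambda\Big(h(X|Y)+h(Y|X)-\log\frac{2\pi e}K\Big),
\end{align}
where $\lambda=2K^2/(\kappa^2+K^2)^2$.
\end{lemma}
\begin{proof}
1) Let $\xi=Q_{xy}/Q=\ell_x\ell_y+\kappa$. Integration by parts gives $\E[\xi|X]=\E[\xi|Y]=0$, $\E[\xi XY]=1$, and
\begin{align}
\E\xi^2=\E\,\xi_{xy}=\kappa^2+\E[\ell_{xx}\ell_{yy}].
\end{align}
Every $T=XY-\varphi(X)-\chi(Y)$ has $\E[T\xi]=1$, so Cauchy--Schwarz gives (\ref{cr}). If $Q$ is Gaussian, a multiple of $\xi$ is itself such a $T$, and equality holds.

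2) Let $G$ be the density proportional to $\exp(-K(x^2+y^2)/2+\kappa xy)$. Define
\begin{align}
\Psi(Q)&=v(Q)-\lambda\big(h(X|Y)+h(Y|X)\big),\\
\psi(z)&=\frac1{\kappa^2+z}-\lambda\log\frac{2\pi e}{\sqrt z}.
\end{align}
Then $\Psi(G)=\psi(K^2)$ and $\psi'(K^2)=0$. We must show that $\Psi(Q)\ge\psi(K^2)$.

\emph{Reduction to regular densities.} Choose smooth, compactly supported functions $f_m,g_m$ with values in $[0,1]$ that converge to $f,g$ almost everywhere. Let $\gamma(x)=e^{(K-K_0)x^2/2}$ and
\begin{align}
Q_m\propto\Big(f_m(x)\gamma(x)+\frac1m\Big)\Big(g_m(y)\gamma(y)+\frac1m\Big)G(x,y).
\end{align}
These densities are regular, converge to $Q$ almost everywhere, and are bounded by a fixed multiple of $P$. By dominated convergence, the joint and marginal entropies converge. So does $\E(XY-\varphi-\chi)^2$ for bounded $\varphi,\chi$. Hence $\Psi(Q)\ge\limsup_m\Psi(Q_m)$, and we may assume that $Q\propto Ge^{u_1(x)+u_2(y)}$ is regular.

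\emph{Rotation.} Let $\epsilon=n^{-1/2}$, and let $(X^n,Y^n)$ have density proportional to
\begin{align}
e^{u_1(\epsilon\sum_ix_i)+u_2(\epsilon\sum_iy_i)}\prod_{i=1}^nG(x_i,y_i).
\end{align}
Apply to both $X^n$ and $Y^n$ an orthogonal matrix with first row $(\epsilon,\dots,\epsilon)$. This produces independent pairs with laws $Q,G,\dots,G$. It preserves $\sum_iX_iY_i$, the class of sums of local functions, and the two conditional entropies. For independent pairs the entropies add, and the residual is at most the sum of the residuals.

Let $Q_i$ be the conditional law of $(X_i,Y_i)$ given $\Pi_i=(X^{i-1},Y_{i+1}^n)$. By (\ref{markov}) and the chain rule,
\begin{align}
h(X^n|Y^n)=\sum_ih(X_i|Y_i,\Pi_i),
\end{align}
and likewise for $h(Y^n|X^n)$. Together with (\ref{super}) and (\ref{pointwise}), this gives
\begin{align}\label{rot}
\Psi(Q)+(n-1)\Psi(G)\ge\sum_{i=1}^n\E\,\Psi(Q_i).
\end{align}

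\emph{One coordinate.} Integrating out $x_{i+1}^n$ and $y^{i-1}$ shows that
\begin{align}
Q_i(x,y)\propto G(x,y)\,e^{a_1(\epsilon x)+a_2(\epsilon y)},
\end{align}
where $e^{a_j(z)}$ is an average of translates of $e^{u_j(z)}$. Hence $a_1,a_2$ and their first three derivatives are bounded, uniformly in $n$, $i$ and $\Pi_i$. In particular $Q_i/G$ is uniformly bounded. All error terms below are uniform in the same sense.

Let $K_j=K-\epsilon^2a_j''(0)$ and $\ell=\log Q_i$. Then
\begin{align}
-\ell_{xx}=K_1+O(\epsilon^3|x|),\qquad-\ell_{yy}=K_2+O(\epsilon^3|y|),
\end{align}
and both lie in $[K/2,2K]$ for large $n$. Part 1) gives
\begin{align}
v(Q_i)\ge\frac1{\kappa^2+K_1K_2}-O(\epsilon^3).
\end{align}
The Brascamp--Lieb inequality \cite{bl} states that a density $e^{-V}$ on $\mathbb R$ with $V''>0$ has variance at most $\E[1/V'']$. Under $Q_i$ it yields $\E\,\mathrm{Var}(X|Y)\le1/K_1+O(\epsilon^3)$, so
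\begin{align}
h(X|Y)\le\frac12\log\frac{2\pi e}{K_1}+O(\epsilon^3).
\end{align}
The same bound holds for $h(Y|X)$ with $K_2$. Since $K_1K_2=K^2+O(\epsilon^2)$ and $\psi'(K^2)=0$,
\begin{align}
\Psi(Q_i)\ge\psi(K_1K_2)-O(\epsilon^3)\ge\psi(K^2)-O(\epsilon^3).
\end{align}
Substituting in (\ref{rot}) gives $\Psi(Q)\ge\psi(K^2)-O(n^{-1/2})$. Let $n\to\infty$.
\end{proof}

\end{document}
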